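# The $p$-adic Plancherel formula for $\mathrm{GL}_2(\mathbf Q_p)$ and Kato's local $\varepsilon$-isomorphism

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a Plancherel formula for $p$-adic representations of $\mathrm{GL}_2(\mathbf Q_p)$. The role of the Plancherel measure is played by a volume form on the Galois deformation space. We identify it, on a Zariski dense set, with one half of Kato's $\varepsilon$-isomorphism of the adjoint representation.

## Introduction

Let $p\ge5$ be a prime. Local constants enter the classical harmonic analysis of $G=\mathrm{GL}_2(\mathbf Q_p)$ in two ways. The standard $\gamma$-factor describes the Weyl element in the Kirillov model, and the adjoint $\gamma$-factor is the Plancherel density [HII].

Kato's local $\varepsilon$-conjecture [Ka], [FK] proposes a $p$-adic counterpart of local constants, in the form of trivializations of determinants of Galois cohomology. Nakamura [N2] and Rodrigues Jacinto [RJ] established the $p$-adic version of the first phenomenon: the Weyl element, acting through the $p$-adic Langlands correspondence, produces Kato's isomorphism in dimension 2.

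This article establishes the $p$-adic version of the second. There is no bounded $p$-adic Haar measure on $G$, so the formula first has to be formulated. It lives in the top cohomological degree, and the integral over the tempered dual becomes a Grothendieck residue.

### 0.1. A Plancherel formula

**0.1.1. Background and notation.** Let $L/\mathbf Q_p$ be finite, with ring of integers $\mathcal O$, uniformizer $\varpi$ and residue field $\mathbf F$. Let $\chi$ be the cyclotomic character, of weight $1$. Fix $\bar\rho:\mathscr G_{\mathbf Q_p}\to \mathrm{GL}_2(\mathbf F)$ which is *generic*: either absolutely irreducible, or a non-split extension of two characters whose ratio is not $1,\bar\chi^{\pm1}$.

Let $R\simeq\mathcal O[[X_1,X_2,X_3]]$ be its deformation ring with a fixed determinant $\zeta\chi$, and let $\rho^{\rm un}$ be the universal deformation. The $p$-adic Langlands correspondence gives an exact functor $M\mapsto\Pi(M)$ from $R$-modules of finite length to smooth $\mathcal O$-torsion representations of $G$ with central character $\zeta$.

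For every finitely generated such representation $X$ we construct a trace
$$\mathrm{tr}_X:\mathrm{Ext}^4_G(X,X)\longrightarrow L/\mathcal O .$$
If $X$ is compactly induced, a class in $\mathrm{Ext}_G^4(X,X)$ is a derived Hecke operator, and $\mathrm{tr}_X$ takes its value at the identity. So $\mathrm{tr}$ is the analogue of $f\mapsto f(1)$. Its definition involves no Galois representation.

On the spectral side, commutative algebra supplies a trace $\mathrm{ev}:\mathrm{Ext}^4_R(M,M)\to H^4_{\mathfrak m}(R)$ and a residue map $\mathrm{Res}:H^4_{\mathfrak m}(R)\otimes_R\Omega^3_{R/\mathcal O}\to L/\mathcal O$. Differentials are continuous throughout.

Call a closed point $\xi$ of $\mathrm{Spec}\,R[1/p]$ *good* if $V_\xi$ is absolutely irreducible and is a twist of a crystalline representation whose Frobenius eigenvalues have ratio $\lambda\notin\{1,p,p^{-1}\}$. Good points are Zariski dense. The tangent space at $\xi$ is $H^1(\mathbf Q_p,\mathrm{ad}^0V_\xi)$. At a good point, Kato's de Rham $\varepsilon$-isomorphism $\varepsilon^{\rm dR}(\mathrm{ad}^0V_\xi)$ is an alternating $3$-form on this space (§3.1).

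**0.1.2. The main theorem.**

**Theorem A.** *There is a unique $\Phi\in\Omega^3_{R/\mathcal O}$ such that*
$$\mathrm{tr}_{\Pi(M)}(\Pi(b))=\mathrm{Res}\big(\mathrm{ev}(b)\,\Phi\big)$$
*for every $R$-module $M$ of finite length and every $b\in\mathrm{Ext}^4_R(M,M)$. The form $\Phi$ generates $\Omega^3_{R/\mathcal O}$, and at every good point*
$$\Phi_\xi=\pm\tfrac12\,\varepsilon^{\rm dR}(\mathrm{ad}^0V_\xi),$$
*with a sign independent of $\xi$.*

Explicitly, suppose that the Hodge–Tate weights of $V_\xi$ differ by $k\ge1$. Let $z=\lambda\,\partial/\partial\lambda$ be the crystalline tangent vector. Let $y,y'$ be tangent to the two trianguline families through $\xi$, normalized so that the difference of the weights has derivative $1$. We show that
$$\Phi_\xi(z,y,y')=\pm\frac k4\,\mu(\lambda),\qquad \mu(\lambda)=\frac{(1-\lambda)(1-\lambda^{-1})}{(1-p^{-1})(1-p^{-1}\lambda)(1-p^{-1}\lambda^{-1})}. \tag{1}$$
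Up to a constant, $\mu(\lambda)\,d\lambda/\lambda$ is Macdonald's spherical Plancherel measure. The integer $k$ is the dimension of the algebraic representation attached to the weights. Thus a single integral form contains the spherical Plancherel measures of all weights.

**0.1.3. The steps of the proof.** Cyclicity of the trace gives the existence of $\Phi$. It also moves the computation of (1) from $\Pi(V_\xi)$ to a compact induction, and hence to the cohomology of a compact group. There the answer is a product of two terms. The difference of two Green functions on the Bruhat–Tits tree gives $\mu(\lambda)$. A Lie algebra cocycle, which for $k=1$ is the Gelfand–Fuks (Godbillon–Vey) cocycle, gives $k$.

**0.1.4. Earlier work.** Resolutions on the building go back to Schneider–Stuhler [SS] and, for torsion representations, to Colmez [C2] and Vignéras [Vi]. Poincaré duality on compact subgroups is the basis of the duality theories of Kohlhaase [Ko] and Schneider–Sorensen [SSo]. The basis $z,y,y'$ comes from the infinite fern of Gouvêa and Mazur, in its local form [C1], [K2].

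The closest work I know is that of Li, Su and Wu [LSW], who construct traces and perfect pairings in degree 3 for certain locally analytic representations in characteristic zero. To my knowledge, the integral trace, the form $\Phi$ and its relation with $\varepsilon$-isomorphisms are new.

### 0.2. Plancherel formula and Kato's local $\varepsilon$-conjecture

Kato's isomorphisms have been constructed in rank one [Ka], for twists of crystalline representations [BeB], [LVZ], for trianguline families [N1], and in rank two [N2], [RJ]. The family $\mathrm{ad}^0\rho^{\rm un}$ has rank three and belongs to none of these classes.

**Corollary B.** *The fundamental line of $\mathrm{ad}^0\rho^{\rm un}$ has a unique $R$-basis which specializes to $\varepsilon^{\rm dR}$ at every good point, namely $\pm2\Phi$. In particular, any system of $\varepsilon$-isomorphisms as in Kato's conjecture takes the value $\pm2\Phi$ on $\mathrm{ad}^0\rho^{\rm un}$.*

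**Corollary C.** *Let $X,Y$ be representations of finite length in the block of an absolutely irreducible supersingular representation. Then the Yoneda product followed by $\mathrm{tr}_X$ is a perfect pairing*
$$\mathrm{Ext}^i_G(X,Y)\times\mathrm{Ext}^{4-i}_G(Y,X)\to L/\mathcal O .$$

We do not prove the comparison with $\varepsilon^{\rm dR}$ at the de Rham points which are not good. So Corollary B is not the whole of Kato's conjecture for this family.

## 1. Notation and preliminaries

All our constructions commute with finite extensions of $L$, and we enlarge $L$ when convenient. In §§1–2 the symbol $\pm$ denotes a sign depending only on conventions.

Let $Z$ be the centre of $G$, let $K=\mathrm{GL}_2(\mathbf Z_p)Z$, and let $N$ be the normalizer of the standard Iwahori subgroup. A *level* is an open subgroup $J\supset Z$ such that $\bar J=J/Z$ is compact.

The Lie algebra $\mathfrak g$ of $G/Z$ has the basis $u^+,a^+,u^-$, where $a^+=\mathrm{diag}(1,0)$. We identify it with $\mathfrak{sl}_2$ and put
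$$h=2a^+,\qquad \mathrm{Cas}=(h+1)^2+4u^-u^+ .$$

### 1.1. Orientation

Give $G/Z$ the Haar measure with $\mathrm{vol}(\bar K)=1-p^{-2}$. Since $p\ge5$, a group $\bar J$ has no element of order $p$. By Lazard and Serre it satisfies Poincaré duality in dimension $3$. Its orientation character $\det\mathrm{Ad}$ is trivial. For $\eta\in H^3(\bar J,L)=H^3(\mathfrak g,L)$ put
$$\int_J\eta=\frac{\eta(u^+,a^+,u^-)}{\mathrm{vol}(\bar J)} .$$
These maps are compatible with conjugation. They are compatible with corestriction because $\mathrm{cor}\circ\mathrm{res}$ is multiplication by the index.

The first congruence subgroup has volume $p^{-3}$ and Lie lattice $p\langle u^+,a^+,u^-\rangle$. For this subgroup, the integral Lazard isomorphism [HKN, Th. 3.1.1] shows that $\int$ maps $H^3(\bar J,\mathcal O)$ isomorphically onto $\mathcal O$. Corestriction is an isomorphism in top degree, so this holds for every level. We obtain compatible isomorphisms
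$$\int_J:H^3(\bar J,L/\mathcal O)\simeq L/\mathcal O .$$

### 1.2. Smooth torsion representations

All $\mathrm{Ext}$ groups over $G$ or over a level are taken among smooth $\mathcal O$-torsion representations with central character $\zeta$. We write $\mathrm{ind}$ for compact induction to $G$.

If $\sigma$ is an irreducible representation of $K$, then $\mathrm{ind}_K\sigma$ has infinite length and all its proper quotients have finite length ([BL], [Br]; see [DEG, §2]). This has three consequences.

- Finitely generated representations are noetherian, hence finitely presented.
- They have finite length modulo the subcategory of representations of finite length. We call this length the *rank*. It is additive.
- A compact induction from $K$ has no non-zero subrepresentation of rank $0$.

Let $X$ be finitely generated and let $X_0\subset X$ be a finite $K$-stable submodule. Put $X_1=X_0\cap\left(\begin{smallmatrix}0&1\\p&0\end{smallmatrix}\right)X_0$. The pair $(X_0,X_1)$ defines a subsystem of the constant coefficient system $X$ on the Bruhat–Tits tree. Its chain complex is
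$$P(X_0)=\big[\mathrm{ind}_N(X_1\otimes\mathrm{sgn})\to\mathrm{ind}_KX_0\big],$$
where $\mathrm{sgn}$ is the orientation character of an edge.

**Lemma 1.1** (cf. [C2], [Vi])**.** *The submodules $X_0$ for which $P(X_0)\to X$ is a resolution are cofinal.*

*Proof.* A subsystem of a constant system on a tree has $H_1=0$. Put $Y(X_0)=H_0(P(X_0))$, so that $X=\varinjlim Y(X_0)$.

Fix a finite generating submodule $X_0'$. Since $X$ is finitely presented, for $X_0$ large the map $Y(X_0)\to X$ has a section which is the identity on $X_0'\subset X_0$. Write accordingly $Y(X_0)=X\oplus Y'$, and put $X_0''=X_0\cap X$ inside $Y(X_0)$.

The quotient of the system defined by $X_0$ by the one defined by $X_0''$ is a subsystem of the constant system $Y'$. Hence $Y(X_0'')\to Y(X_0)$ is injective. Its image lies in $X$ and contains $X_0'$, so $Y(X_0'')=X$. ∎

### 1.3. The correspondence in families

By [Pa, §§6, 8] there is a pseudocompact $R[G]$-module $\widetilde P$ with the following properties. It is flat over $R$, its special fibre is dual to an admissible representation of finite length, and Colmez's functor sends it to $\rho^{\rm un}$. We put $\Pi(M)=(\widetilde P\otimes_RM^\vee)^\vee$, where $\vee$ is Pontryagin duality.

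Let $\xi:R\to\mathcal O$ be a point with $V=V_\xi$ absolutely irreducible. Then $\Pi^0=\varprojlim\Pi(\mathcal O/\varpi^n)$ is a lattice in the unitary Banach representation $\Pi=\Pi(V)$. A vector $y$ in
$$T_\xi=\mathrm{Der}_{\mathcal O}(R,\mathcal O)=H^1(\mathbf Q_p,\mathrm{ad}^0\rho_\xi)$$
defines a self-extension of $\Pi^0$. A vector $y\in T_\xi[1/p]$ defines deformations $V_y$ and $\Pi_y$ over the dual numbers $L[\epsilon]$.

Let $D_y$ be the $(\varphi,\Gamma)$-module of $V_y$ over the Robba ring $\mathscr R$. By [C2, Ch. V], and by [CD] in the generality needed for self-extensions, there is an exact sequence of topological $L[\epsilon][G]$-modules
$$0\to(\Pi_y^{\rm an})^*\otimes(\zeta\circ\det)\to D_y\boxtimes\mathbf P^1\to\Pi_y^{\rm an}\to0. \tag{2}$$
Here $D_y$ is the closed subspace of sections supported on $\mathbf Z_p$. It is stable under $\left(\begin{smallmatrix}1&0\\p\mathbf Z_p&1\end{smallmatrix}\right)$, and $\mathrm{diag}(p,1)$ and $\mathrm{diag}(\mathbf Z_p^\times,1)$ act on it through $\varphi$ and $\Gamma$.

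### 1.4. Residues

Put $\mathscr H=H^4_{\mathfrak m}(R)$. The ring $R$ is regular of dimension $4$. So for $M,M'$ of finite length,
$$\mathrm{Ext}^4_R(M,M')=\mathrm{Ext}^4_R(M,R)\otimes_R M'=\mathrm{Hom}_R(M,\mathscr H)\otimes_RM' .$$
For $M=M'$, evaluation gives the map $\mathrm{ev}$ to $\mathscr H$. The residue identifies $\Omega^3_{R/\mathcal O}$ with $\mathrm{Hom}_{\mathcal O}(\mathscr H,L/\mathcal O)$.

Take $M=\mathcal O/\varpi^n$, viewed as an $R$-module through $\xi$. Let $\beta\in\mathrm{Ext}^1_R(M,M)$ be the class of $\mathcal O/\varpi^{2n}$. Choose coordinates centred at $\xi$. The Koszul complex of $(\varpi^n,X_1,X_2,X_3)$ gives, for $t_1,t_2,t_3\in T_\xi$ and $\omega\in\Omega^3_{R/\mathcal O}$,
$$\mathrm{Res}\big(\mathrm{ev}(t_3\,t_2\,\beta\,t_1)\,\omega\big)=\pm\varpi^{-n}\omega_\xi(t_1,t_2,t_3)\quad\text{in }L/\mathcal O. \tag{3}$$

### 1.5. Good points

Crystalline points with distinct weights and $\lambda\ne1,p^{\pm1}$ are Zariski dense in the unrestricted deformation space [C1], [K2]. As $p$ is odd, that space is the product of ours with a space of twisting characters. The reducible locus is a proper closed subset. Hence good points are dense.

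Let $V$ be good, with weights differing by $k$, Frobenius eigenvalues $\alpha,\alpha'$ and $\lambda=\alpha/\alpha'$. Irreducibility gives $|v_p(\lambda)|<k$. Let $\mathscr V$ be the set of vertices of the tree, $v_0$ the vertex fixed by $K$, and $T$ the adjacency operator on $L[\mathscr V]$.

There are a twist $W$ of $\mathrm{Sym}^{k-1}$ with central character $\zeta$, and numbers $s,s'$ with $ss'=p$ and $s/s'=\lambda^{\pm1}$, with the following properties. Put $\tau=s+s'$ and $\pi=L[\mathscr V]/(T-\tau)$, which is irreducible.

- The locally algebraic vectors of $\Pi$ are $\Pi^{\rm alg}=\pi\otimes W$, and $\Pi$ is their completion for any finitely generated $\mathcal O[G]$-lattice [BB], [C2].
- $\Pi^{\rm an}$ is the amalgamated sum over $\Pi^{\rm alg}$ of two locally analytic principal series $B_s$ and $B_{s'}$ [Li]. Its socle is $\Pi^{\rm alg}$. The quotients $Q_s=B_s/\Pi^{\rm alg}$ and $Q_{s'}$ are non-isomorphic irreducible principal series.

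We use the following standard models.

The locally algebraic vectors of $B_s$ are $I_s\otimes W$. Here $I_s$ is the smooth principal series spanned by the oriented edges $e$, with relations $\sum e'=s\,e$, where $e'$ runs through the $p$ edges which prolong $e$.

Let $\mathscr F_m$ be the space of locally analytic functions on $\mathbf Z_p$, on which $u^+,a^+,u^-$ act by
$$f\,\partial_x-\tfrac m2f',\qquad f=-1,\ -x,\ x^2\ \text{ respectively}.$$
Then $\mathrm{Cas}=(m+1)^2$ on $\mathscr F_m$. The sections of $B_s$ over $\mathbf Z_p\subset\mathbf P^1$ form $\mathscr F_{k-1}$, and $W$ is the space of polynomials of degree $<k$. The sections of $Q_s$ form $\mathscr F_{-k-1}$, and the quotient map is $\partial_x^k$.

For $b\in\mathbf Z_p$ and $n\ge0$, the matrix $\left(\begin{smallmatrix}p^n&b\\0&1\end{smallmatrix}\right)$ sends $\phi\in B_s$, supported on $\mathbf Z_p$, to $\gamma^n\phi((x-b)/p^n)$, where
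$$v_p(\gamma)=v_p(s)+\tfrac{k-1}2=\tfrac12\big(k\pm v_p(\lambda)\big)\in\ ]0,k[. \tag{4}$$

## 2. The $p$-adic Langlands correspondence and the Plancherel formula

### 2.1. The trace

Let $J$ be a level and $\sigma$ a finite representation of $J$. Injective representations of $J$ are summands of representations induced from divisible $Z$-modules. So there is a spectral sequence
$$H^i(\bar J,\mathrm{Ext}^j_{\mathcal O}(\sigma,X))\Rightarrow\mathrm{Ext}^{i+j}_J(\sigma,X).$$
It shows that $\mathrm{Ext}^i_J(\sigma,X)=0$ for $i>4$, and that
$$\mathrm{Ext}^4_J(\sigma,X)=H^3(\bar J,\sigma^\vee\otimes_{\mathcal O}X).$$

For $C=\mathrm{ind}_J\sigma$ we define $\mathrm{tr}_C$ as the composite
$$\mathrm{Ext}^4_G(C,C)=H^3(\bar J,\sigma^\vee\otimes C)\xrightarrow{\rm pr}H^3(\bar J,\sigma^\vee\otimes\sigma)\to H^3(\bar J,L/\mathcal O)\xrightarrow{\int_J}L/\mathcal O, \tag{5}$$
where $\mathrm{pr}$ is evaluation at the identity. On a finite sum of compact inductions we add the diagonal terms.

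**Lemma 2.1.** *Let $C,C'$ be such sums, $f\in\mathrm{Hom}_G(C,C')$ and $b\in\mathrm{Ext}_G^4(C',C)$. Then $\mathrm{tr}_C(bf)=\mathrm{tr}_{C'}(fb)$.*

*Proof.* We may take $C=\mathrm{ind}_J\sigma=\bigoplus_{G/J}g\sigma$ and $C'=\mathrm{ind}_{J'}\sigma'$. For $g\in J'\backslash G/J$ put $J_g=J'\cap gJg^{-1}$. The map $f$ has $J_g$-equivariant components $f_g:g\sigma\to\sigma'$. By Shapiro's lemma, $b$ is a finite sum $\sum_g\mathrm{cor}\,b_g$. Here $b_g\in H^3(\bar J_g,\sigma'^\vee\otimes g\sigma)$ is obtained by restricting $b$ and projecting to $g\sigma$.

The value of $fb$ at the identity is $\sum_g\mathrm{cor}(f_gb_g)$. By the projection formula, that of $bf$ is $\sum_g\mathrm{cor}\big(g^{-1}(b_gf_g)\big)$. By §1.1 both traces equal $\sum_g\int_{J_g}\langle b_g\rangle$, where $\langle\ell\otimes v\rangle=\ell(f_gv)$. ∎

**Proposition 2.2.** *The maps (5) extend canonically to maps $\mathrm{tr}_X:\mathrm{Ext}^4_G(X,X)\to L/\mathcal O$ for all finitely generated $X$. For $a\in\mathrm{Ext}^i_G(X,Y)$ and $b\in\mathrm{Ext}^{4-i}_G(Y,X)$ one has $\mathrm{tr}_X(ba)=\mathrm{tr}_Y(ab)$ if $i=0$, and $\mathrm{tr}_X(ba)=\pm\mathrm{tr}_Y(ab)$ if $i=1$.*

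*Proof.* Let $P,P'$ be bounded complexes of finite sums of compact inductions. Morphisms in the derived category are computed by a spectral sequence
$$E_1^{j,t}=\bigoplus_i\mathrm{Ext}_G^t(P^i,P'^{\,i+j})\Rightarrow\mathrm{Hom}(P,P'[j+t]),$$
which is functorial for chain maps. It vanishes for $t>4$, so it has an edge map $\mathrm{Hom}(P,P'[4])\to E_2^{0,4}$.

For $P=P'$, represent the image of $b$ by classes $b^i\in\mathrm{Ext}_G^4(P^i,P^i)$ and put
$$\mathrm{tr}_P(b)=\sum_i(-1)^i\mathrm{tr}_{P^i}(b^i).$$
By Lemma 2.1 this sum kills the image of $d_1$, so it is well defined. The same lemma gives $\mathrm{tr}_P(bf)=\mathrm{tr}_{P'}(fb)$ for every chain map $f:P\to P'$. In particular the trace is invariant under quasi-isomorphisms. A shift changes it only by a sign.

Now let $X$ be a bounded complex of finitely generated representations. Using Lemma 1.1 from left to right, choose resolutions $P(X^i_0)$ with $dX_0^i\subset X_0^{i+1}$. Their total complex is quasi-isomorphic to $X$, and it defines $\mathrm{tr}_X$. Two choices are dominated by a third, so $\mathrm{tr}_X$ is independent of them. It agrees with (5) when $X$ is a compact induction.

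Every chain map lifts to suitable resolutions, so cyclicity holds for all chain maps. This settles $i=0$. If $a$ is the class of $0\to Y\to E\to X\to0$, apply it to the two chain maps $X\xleftarrow{\sim}[Y\to E]\to Y[1]$. ∎

### 2.2. The Plancherel form

**Proposition 2.3.** *There is a unique $\Phi\in\Omega^3_{R/\mathcal O}$ with $\mathrm{tr}_{\Pi(M)}(\Pi(b))=\mathrm{Res}(\mathrm{ev}(b)\Phi)$ for all $M$ and $b$.*

*Proof.* $\mathrm{Ext}$ groups between $R$-modules of finite length can be computed among such modules. So the exact functor $\Pi$ acts on them. Put $t_M(b)=\mathrm{tr}_{\Pi(M)}(\Pi(b))$.

For an open ideal $I$ we have $\mathrm{Ext}^4_R(R/I,R/I)=\mathscr H[I]$, so $t_{R/I}$ is a map $\theta_I:\mathscr H[I]\to L/\mathcal O$. Suppose that $I$ kills $M$, and let $\phi\in\mathrm{Hom}_R(M,\mathscr H)$ and $m\in M$. The class $\phi\otimes m$ is the composite of $\phi\otimes1\in\mathrm{Ext}^4_R(M,R/I)$ with $m:R/I\to M$. Cyclicity gives
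$$t_M(\phi\otimes m)=\theta_I(\phi(m)).$$
Hence the $\theta_I$ glue to a map $\theta:\mathscr H\to L/\mathcal O$, and $\theta$ is the unique map with $t_M=\theta\circ\mathrm{ev}$ for all $M$. We conclude by §1.4. ∎

### 2.3. Three tangent vectors

For the rest of §2, fix a good point $\xi$ and keep the notation of §1.5.

The twisted crystalline deformations of $V$, with fixed weights, twist and determinant, form a smooth curve [K1]. The ratio $\lambda$ is a local coordinate on it. Along the curve $\tau=s+p/s$ with $s^2=p\lambda^{\pm1}$, so $\tau$ is a local coordinate too. Put $z=\lambda\,\partial/\partial\lambda$.

The $(\varphi,\Gamma)$-module $D$ of $V$ has two saturated submodules $\mathscr R(\delta)$ and $\mathscr R(\delta')$, attached to $\alpha$ and $\alpha'$. Both have the larger weight, and $\delta(p)/\delta'(p)=\lambda$.

The ratio of $\delta$ to the character of $D/\mathscr R(\delta)$ is $x^k\mathrm{unr}(\lambda)$. The corresponding $H^2$ vanishes because $\lambda\neq p^{-1}$. So there is a tangent vector $y$ such that $\mathscr R(\delta)$ lifts to a submodule $\mathscr R_{L[\epsilon]}(\delta_\epsilon)$ of $D_y$, with weight increased by $\epsilon/2$. Choose $y'$ in the same way for $\delta'$.

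**Theorem 2.4.** *We have $\Phi_\xi(z,y,y')=\pm\frac k4\mu(\lambda)$.*

The proof occupies §§2.4–2.7.

### 2.4. Reduction to a compact group

Let $W^0\subset W$ be a $K$-stable lattice. Put $C^0=\mathrm{ind}_KW^0\subset L[\mathscr V]\otimes W$, let $\widehat C^0$ be its $\varpi$-adic completion, and put $\widehat C=\widehat C^0[1/p]$. Let $\iota:\widehat C\to\Pi$ be the natural map. We also write $\iota$ for its restriction to $W=[v_0]\otimes W$.

**Lemma 2.5.** *The sequence*
$$0\to\widehat C\xrightarrow{T-\tau}\widehat C\xrightarrow{\ \iota\ }\Pi\to0 \tag{6}$$
*is exact. Its pushout along $\iota$ is the self-extension of $\Pi$ attached to $\partial/\partial\tau$.*

*Proof.* Let $\Theta$ be the image of $C^0$ in $\Pi^{\rm alg}$, and let $S$ be the kernel. By [BB], $\widehat\Theta$ is a lattice in $\Pi$. So $\iota$ is onto, with kernel $\widehat S[1/p]$.

By §1.2, $S/\varpi$ is generated by finitely many elements of $S$. These lie in the image of $T-\tau$. Successive approximation shows that $(T-\tau)\widehat C^0$ is commensurable with $\widehat S$.

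By the snake lemma, commensurable lattices have reductions of the same rank. Moreover $S/\varpi$ has the same rank as $C^0/\varpi$, because $\Theta/\varpi$ has finite length. So the kernel of $T-\tau$ on $\widehat C^0$ reduces to a subrepresentation of $C^0/\varpi$ of rank $0$. This kernel is therefore zero, and (6) is exact.

For the second assertion, parametrize a small disc of good points on the crystalline curve by a map $R\to\mathcal O[[u]]$. The module
$$\big(\widetilde P\,\widehat\otimes_R\,\mathcal O[[u]]\otimes_{\mathcal O}W^0\big)_{\bar K}[1/p]$$
is finitely generated over $\mathcal O[[u]][1/p]$, by admissibility and Nakayama's lemma. Its fibre at a closed point $u$ is dual to the line $\mathrm{Hom}_K(W,\Pi(V_u))$, on which $T$ acts by $\tau(u)$. So the module is invertible, and $T$ acts on it by the function $\tau(u)$.

Reducing modulo $u^2$, we find that $\mathrm{Hom}_K(W,\Pi_{\partial/\partial\tau})$ is free of rank one over $L[\epsilon]$, with $T=\tau+\epsilon$. A suitable generator gives a map $\widehat C\to\Pi_{\partial/\partial\tau}$ which lifts $\iota$ and sends $(T-\tau)c$ to $\epsilon\,\iota(c)$. This is the required morphism of extensions. ∎

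Let $\mathrm{pr}:\widehat C\to W$ be the component at $v_0$. Pushing (6) out along $\mathrm{pr}$ gives an extension of Banach representations of $K$:
$$0\to W\to\mathscr E\to\Pi\to0,\qquad\mathscr E=\widehat C/(T-\tau)\ker(\mathrm{pr}).$$
The first map is $w\mapsto(T-\tau)[v_0]\otimes w$. Write $d_{\mathscr E},d_y,d_{y'}$ for the connecting maps of $\mathscr E,\Pi_y,\Pi_{y'}$ in the continuous cohomology $H^*(\bar K,\mathrm{Hom}(W,-))$.

**Lemma 2.6.** *We have $\Phi_\xi(\partial/\partial\tau,y,y')=\pm\int_K\mathrm{Tr}_W(d_{\mathscr E}\,d_{y'}\,d_y\,\iota)$.*

*Proof.* Multiply $y$, $y'$, $\iota$ and the class $a$ of (6) by powers of $\varpi$. We may then assume that $y,y'\in T_\xi$, that $\iota(\widehat C^0)\subset\Pi^0$, and that $a$ comes from an extension of $\Pi^0$ by $\widehat C^0$.

By Lemma 2.5, $\iota a$ agrees rationally with the corresponding multiple $t$ of $\partial/\partial\tau$. After multiplying $a$ once more, $t\in T_\xi$ and the two extensions agree integrally. By multilinearity it suffices to prove the formula for these rescaled classes.

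Denote reduction modulo $\varpi^n$ by a subscript $n$, so that $C_n=\mathrm{ind}_KW_n$. By (3) and Proposition 2.2,
$$\varpi^{-n}\Phi_\xi(t,y,y')=\pm\mathrm{tr}_{\Pi_n}(y'y\,\beta\,\iota\,a)=\pm\mathrm{tr}_{C_n}(a\,y'y\,\beta\,\iota)\quad\text{in }L/\mathcal O .$$

The sequence $0\to W^0\to W^0\to W_n\to0$ defines maps
$$\kappa:H^i(\bar K,\mathrm{Hom}_{\mathcal O}(W^0,X))\to\mathrm{Ext}^{i+1}_K(W_n,X).$$
They anticommute with connecting maps in $X$, and $\kappa(\iota)=\pm\beta\iota$. So the value of $ay'y\beta\iota$ at the identity is $\pm\kappa(d_{\mathscr E}d_{y'}d_y\iota)$.

For $i=3$ and $X=W_n$, the map $\kappa$ is induced by $\mathrm{Hom}(W^0,W_n)\to W_n^\vee\otimes W_n$. The composite of this map with evaluation is $\pm\varpi^{-n}\mathrm{Tr}_W$. By (5), the formula holds modulo $\varpi^n$. Since $n$ is arbitrary, it holds. ∎

### 2.5. Green functions

**Lemma 2.7.** *The inclusion $B_s\to\Pi$ lifts to a continuous $K$-equivariant map $S_s:B_s\to\mathscr E$, and likewise for $s'$. The difference $S_s-S_{s'}:\Pi^{\rm alg}\to W$ sends $[v_0]\otimes w$ to $c\,w$, where*
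$$c=\frac1{s-s^{-1}}-\frac1{s'-s'^{-1}}=\frac{(p+1)(s'-s)}{(s^2-1)(s'^2-1)} .$$

*Proof.* For an oriented edge $e=(v,v')$ put $m(e)=[v']-s^{-1}[v]$. Summing over the edges which prolong $e$ gives
$$\sum m(e')-s\,m(e)=(T-\tau)[v']. \tag{7}$$
So $m$ induces an isomorphism $I_s\simeq\pi$.

The edges pointing away from $v_0$, with the relations among them, present $I_s$ as the space of locally constant functions on $\mathbf P^1$. For these edges $v'\ne v_0$. By (7), the rule $S_s(e\otimes w)=m(e)\otimes w$ for such $e$ therefore defines a $K$-equivariant lift $\Pi^{\rm alg}\to\mathscr E$.

The sum of $m(e)$ over the $p+1$ edges starting at $v_0$ is $(T-\tau)[v_0]+(s-s^{-1})[v_0]$. Hence
$$S_s([v_0]\otimes w)=[v_0]\otimes w+\frac{(T-\tau)[v_0]\otimes w}{s-s^{-1}},$$
which gives the value of $c$.

It remains to extend $S_s$ to $B_s$. Let $e_0$ be the edge ending at $v_0$ and pointing towards $\mathbf Z_p$. Take $g=\left(\begin{smallmatrix}p^n&b\\0&1\end{smallmatrix}\right)$ with $n\ge1$ and $b\in\mathbf Z_p$. Then $S_s(g(e_0\otimes w))$ is the image of $g(m(e_0)\otimes w)$, which is bounded in $\widehat C$ independently of $g$. Thus the vectors
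$$\gamma^n\,S_s\Big(\mathbf 1_{b+p^n\mathbf Z_p}\Big(\frac{x-b}{p^n}\Big)^j\Big),\qquad 0\le j<k,$$
are bounded.

By (4), the theorem of Amice–Vélu and Vishik [C3, §II.3] applies on $\mathbf Z_p$ and on its $K$-translates. It extends $S_s$ continuously by $S_s(\phi)=\lim S_s(\phi_n)$. Here, on each disc of level $n$, $\phi_n$ is the element of $W$ with the same $(k-1)$-jet as $\phi$ at an arbitrary point of the disc.

The group $K$ permutes these approximations, so the extension is $K$-equivariant. The inclusion $B_s\to\Pi$ satisfies the same bound for all $j$, so it is given by the same limit. Hence $S_s$ lifts it. ∎

### 2.6. Trianguline deformations

**Lemma 2.8.** *One can order $s,s'$ so that $s/s'=\lambda$ and the following holds. The projections of $\Pi^{\rm an}$ onto $Q_{s'}$ and $Q_s$ lift to surjections*
$$\Pi_y^{\rm an}\to Q_{s',\epsilon},\qquad\Pi_{y'}^{\rm an}\to Q_{s,\epsilon}$$
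*onto principal series over $L[\epsilon]$, whose sections over $\mathbf Z_p$ form $\mathscr F_{-k-1-\epsilon}$. Moreover $\mathrm{Cas}=(k+\epsilon)^2$ on $\Pi_y^{\rm an}$ and on $\Pi_{y'}^{\rm an}$.*

*Proof.* Let $\ell\in D_y$ be the standard basis of $\mathscr R_{L[\epsilon]}(\delta_\epsilon)$. In (2) it is an eigenvector for the diagonal torus. The centre acts by $\zeta=\chi^{-1}\det V$, so $h\ell=(k+1+\epsilon)\ell$.

Since $V$ is irreducible, $\delta(p)$ is not a unit. Hence $\ell$ maps to $0$ in the unitary representation $\Pi_y$. So $\ell$ is a continuous linear form on $\Pi_y^{\rm an}$.

*The form $\ell$ is killed by $u^-$.* The vector $u^-\ell$ lies in $D_y$, and $(\varphi,\Gamma)$ acts on it by $\delta_\epsilon x^{-1}$. Now $D(\delta^{-1}x)$ is an extension of $\mathscr R(x^{1-k}\mathrm{unr}(\lambda^{-1}))$ by $\mathscr R(x)$. Neither of these has invariants, because $\lambda\ne1$. So $u^-\ell=0$.

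*The form $\ell$ is fixed by the lower unipotent group $U^-$.* On $\Pi^{\rm alg}/u^-\Pi^{\rm alg}$ the element $h$ acts by $k-1$. The spaces $Q_s/u^-Q_s$ and $Q_{s'}/u^-Q_{s'}$ are lines. Indeed $u^-$ is surjective away from $0\in\mathbf P^1$, and on germs at $0$ it sends $x^j$ to $(j+k+1)x^{j+1}$.

Consider the continuous forms on $\Pi_y^{\rm an}$ which are killed by $u^-$ and have generalized $h$-eigenvalue $k+1$. By the above they form a finite-dimensional space. This space is stable under $U^-$, which acts on it with derivative zero. So an open subgroup of $U^-$ fixes $\ell$. Conjugating by the torus shows that all of $U^-$ does.

*The quotient.* View $\ell$ as an $L[\epsilon]$-linear map $\Pi_y^{\rm an}\to L[\epsilon]$. It is onto because $\epsilon\ell\ne0$. Frobenius reciprocity turns it into a map to a principal series over $L[\epsilon]$ with $m=-k-1-\epsilon$.

Modulo $\epsilon$ we get a non-zero map from $\Pi^{\rm an}$ to an irreducible principal series with $m=-k-1$. This must be the projection onto $Q_s$ or $Q_{s'}$. In particular the map over $L[\epsilon]$ is onto.

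Since $\delta\ne\delta'$, the vector $y'$ gives the other quotient. Order $s,s'$ so that $y$ gives $Q_{s'}$. The element $\mathrm{diag}(p,1)$ acts on $(Q_s/u^-Q_s)^*$ by $s^{-1}$ times a constant which is the same for $s$ and $s'$. Hence $\lambda=\delta(p)/\delta'(p)=s/s'$.

Finally, $\mathrm{Cas}-k^2$ on $\Pi_y^{\rm an}$ induces a $G$-endomorphism of $\Pi^{\rm an}$, which is scalar by §1.5. So $\mathrm{Cas}$ acts by an element of $L[\epsilon]$, and this element can be read off on $Q_{s',\epsilon}$. The same applies to $y'$. ∎

### 2.7. A Lie algebra cocycle and the end of the proof

**Lemma 2.9.** *An extension of $\mathfrak g$-modules $0\to\mathscr F_{k-1}\to E\to W\to0$ on which $\mathrm{Cas}=k^2$ is split.*

*Proof.* On $\mathscr F_{k-1}$ the operator $u^+$ is surjective, and $h=k-1$ on its kernel. Lift a highest weight vector of $W$ to $v\in E$ with $u^+v=0$. The condition on $\mathrm{Cas}$ gives $(h+1+k)(h+1-k)v=0$.

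The vector $(h+1-k)v$ lies in the kernel of $u^+$ on $\mathscr F_{k-1}$, where $h+1+k=2k$. So it vanishes. Then $(u^-)^kv$ lies in the same kernel and has weight $-k-1$, so it vanishes too. Thus $v$ generates a copy of $W$. ∎

**Lemma 2.10.** *We have $\displaystyle\int_K\mathrm{Tr}_W(d_{\mathscr E}d_{y'}d_y\iota)=\pm\frac{c\,k}{2(1-p^{-2})}$.*

*Proof.* Passing to locally analytic vectors is exact on admissible Banach representations [ST]. Locally analytic cochains lift along surjections of spaces of compact type. So we may compute the three connecting maps with locally analytic cochains.

Differentiation at the identity is a functorial chain map to Lie algebra cochains. For trivial coefficients it induces Lazard's isomorphism [HKN, §4]. We may therefore work in $H^*(\mathfrak g,\mathrm{Hom}(W,-))$.

Let $B_y$ be the kernel of $\Pi_y^{\rm an}\to Q_{s',\epsilon}$. It is a self-extension of $B_s$. By Lemma 2.7, the quotient $\mathscr E^{\rm an}/S_{s'}(B_{s'})$ is the pushout of
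$$0\to\Pi^{\rm alg}\to B_s\xrightarrow{q}Q_s\to0$$
along $S_s-S_{s'}$. Lemma 2.8 and the functoriality of connecting maps give
$$d_{\mathscr E}d_{y'}d_y\iota=(S_s-S_{s'})_*\,\eta,\qquad \eta=d_{B_s}\,d_{Q_{s,\epsilon}}\,q\,d_{B_y}\,\iota\in H^3(\mathfrak g,\mathrm{End}\,W)\otimes\pi .$$

The class $\eta$ is $K$-invariant, and $K$ acts trivially on $H^3(\mathfrak g,\mathrm{End}\,W)=H^3(\mathfrak g,L)$. So $\eta=\eta_0\otimes[v_0]$, and the class we want is $c\,\eta_0$.

We compute $\eta_0$ by restricting sections to $\mathbf Z_p$, where $[v_0]$ is a non-zero constant. By Lemma 2.8, $\mathrm{Cas}=(k+\epsilon)^2$ on $B_y$, as on $\mathscr F_{k-1+\epsilon}$. Both modules give an extension of $W$ by $\mathscr F_{k-1}$, and Lemma 2.9 applies to the Baer difference of these two extensions. So we may replace $B_y$ by $\mathscr F_{k-1+\epsilon}$.

Write elements of $\mathfrak g$ as vector fields $f\partial_x$ with $\deg f\le2$, and write $w=\sum_{j<k}w_jx^j\in W$. We obtain successively the cocycles
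$$d_{B_y}\iota:\ f\mapsto\big(w\mapsto-\tfrac12f'w\big),$$
$$q\,d_{B_y}\iota:\ f\mapsto\big(w\mapsto-\tfrac{k!}2f''w_{k-1}\big),$$
$$d_{Q_{s,\epsilon}}\,q\,d_{B_y}\iota:\ (f,g)\mapsto\big(w\mapsto-\tfrac{k!}4\,\nu(f,g)\,w_{k-1}\big).$$
Here $\nu(f,g)=f'g''-g'f''$ is a constant.

The last cocycle lifts through $\partial_x^k$ to the cochain $-\frac14\nu\cdot A$, where $A(w)=w_{k-1}x^k$. We have $\nu(1,\cdot)=0$ and $\nu(x,x^2)=2$. So only one term survives in the coboundary of this cochain at $(1,x,x^2)$, namely $-\frac12[\partial_x,A]$.

The endomorphism $[\partial_x,A]$ of $W$ is $w\mapsto k\,w_{k-1}x^{k-1}$, and its trace is $k$. Hence $\mathrm{Tr}_W\,\eta_0(u^+,a^+,u^-)=\pm k/2$. It remains to divide by $\mathrm{vol}(\bar K)$. ∎

*Proof of Theorem 2.4.* From $s^2=p\lambda$ we get $z=\frac{s-s'}2\,\partial/\partial\tau$. We also have
$$(s-s')^2=-p(1-\lambda)(1-\lambda^{-1}),\qquad (s^2-1)(s'^2-1)=p^2(1-p^{-1}\lambda)(1-p^{-1}\lambda^{-1}).$$
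Therefore $c\,(s-s')=(1-p^{-2})\,\mu(\lambda)$. The theorem follows from Lemmas 2.6 and 2.10. ∎

## 3. Kato's $\varepsilon$-isomorphism for the adjoint representation

### 3.1. The isomorphism $\varepsilon^{\rm dR}$

Let $E,H,F$ be the standard basis of $\mathfrak{sl}_2$. The element $E\wedge H\wedge F$ is invariant under $\mathrm{GL}_2$, so it trivializes the determinant of every $\mathrm{ad}^0$.

Since $\bar\rho$ is generic, $H^0$ and $H^2$ of $\mathrm{ad}^0\bar\rho$ vanish. So the cohomology of $\mathrm{ad}^0\rho^{\rm un}$ is the tangent module of $R$, placed in degree $1$. Its fundamental line is therefore $\Omega^3_{R/\mathcal O}$.

Let $V$ be good. Then $U=\mathrm{ad}^0V$ is crystalline with weights $-k,0,k$. Put $\mathsf D=\mathbf D_{\rm cris}(U)$. The isomorphism $\varepsilon^{\rm dR}(U)$ is the product of three terms ([N2, §2.1], [RJ, §3.2]).

- The local constant of the Weil–Deligne representation, which is $1$ here.
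- The factor $\big(\Gamma^*(k)\Gamma^*(0)\Gamma^*(-k)\big)^{-1}=(-1)^kk$, where $\Gamma^*(r)$ is the leading Laurent coefficient of $\Gamma$ at $r$.
- The determinant of the Bloch–Kato sequence
$$0\to\mathsf D\xrightarrow{(1-\varphi,\,1)}\mathsf D\oplus\mathsf D/\mathrm{Fil}^0\to H^1_f(\mathbf Q_p,U)\to0, \tag{8}$$
spliced with the dual of the sequence for $U^*(1)$.

The determinant of (8) is an isomorphism of lines $\mathsf l:H^1_f(\mathbf Q_p,U)\to\mathsf D/\mathrm{Fil}^0$. The dual sequence contributes $\exp^*$ and the factor $\det(1-p^{-1}\varphi^{-1}\mid\mathsf D)^{-1}$. Since $z\in H^1_f$, we get, up to a universal sign,
$$\varepsilon^{\rm dR}(U)(z,y,y')=\frac{(-1)^kk}{\det(1-p^{-1}\varphi^{-1}\mid\mathsf D)}\cdot\frac{\mathsf l(z)\wedge\exp^*y\wedge\exp^*y'}{E\wedge H\wedge F}. \tag{9}$$

### 3.2. Interpolation

**Proposition 3.1.** *Up to a universal sign, $\varepsilon^{\rm dR}(U)(z,y,y')=(-1)^k\frac k2\,\mu(\lambda)$.*

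*Proof.* Twist $V$ so that it is crystalline. As $V$ is irreducible, we can choose Frobenius eigenvectors $e,e'$ for $\alpha,\alpha'$ such that $e+e'$ spans the Hodge line.

Write $E,H,F$ in the basis $e,e'$. Then $\varphi$ acts on them by $\lambda,1,\lambda^{-1}$. So the determinant in (9) is the denominator of $\mu(\lambda)$. The subspace $\mathrm{Fil}^0\mathsf D$ is the stabilizer of the Hodge line. In $\mathsf D/\mathrm{Fil}^0$ we have $\bar H=2\bar E$ and $\bar F=-\bar E$.

The deformation $z$ multiplies $\varphi$ by $1+\epsilon H/2$ and keeps the filtration. So in (8) it is the image of $\pm(H/2,0)$. The exterior product of this vector with the images of $E,H,F$ is
$$\big((1-\lambda)E,\bar E\big)\wedge(0,2\bar E)\wedge\big((1-\lambda^{-1})F,-\bar E\big)\wedge(H/2,0).$$
Hence $\mathsf l(z)=\pm(1-\lambda)(1-\lambda^{-1})\bar E$.

By definition, the cocycle $y$ is cohomologous to $\exp^*(y)\log\chi$ in $\mathbf B_{\rm dR}^+\otimes U$. The submodule $\mathscr R(\delta)$ lifts, with weight increased by $\epsilon/2$. So $\exp^*y$ preserves $Le$ and acts on it by $1/2$. It also preserves the Hodge line and has trace zero. This determines it, and the same argument applies to $y'$:
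$$\exp^*y=\tfrac12H-E,\qquad\exp^*y'=-\tfrac12H-F .$$
Therefore $E\wedge\exp^*y\wedge\exp^*y'=-\frac12E\wedge H\wedge F$. Substituting in (9) gives the result. ∎

*Proof of Theorem A.* Existence and uniqueness of $\Phi$ are Proposition 2.3.

At a good point $\mu(\lambda)\ne0$, so $z,y,y'$ is a basis of the tangent space by Proposition 3.1. Comparing with Theorem 2.4 gives
$$\Phi_\xi=\pm\tfrac12\,\varepsilon^{\rm dR}(\mathrm{ad}^0V_\xi).$$
The sign is $(-1)^k$ times a universal one. By local class field theory $(-1)^k=(\zeta\chi)(-1)$, so the sign is independent of $\xi$.

Now choose one good point $\xi$. Benois and Berger [BeB] proved the conjecture $C_{\rm EP}$ for crystalline representations of $\mathscr G_{\mathbf Q_p}$ (see [LVZ] for coefficients). It says that $\varepsilon^{\rm dR}$ is a basis of the fundamental line of any stable lattice. Hence $\Phi_\xi$ generates $\bigwedge^3T_\xi^*$. Since $R$ is local, $\Phi$ generates $\Omega^3_{R/\mathcal O}$. ∎

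*Proof of Corollary B.* This follows from Theorem A, §3.1 and the density of good points. ∎

*Proof of Corollary C.* Let $\bar\rho$ be the absolutely irreducible representation attached to the block. By [Pa], the functor $\Pi$ is an equivalence onto the representations of finite length in the block. It preserves all $\mathrm{Ext}$ groups, because injective locally finite representations remain injective among smooth ones [Pa, §5].

Local duality for the regular ring $R$ says that $(a,b)\mapsto\mathrm{Res}(\mathrm{ev}(ba)\,\omega)$ is a perfect pairing for any generator $\omega$ of $\Omega^3_{R/\mathcal O}$. Take $\omega=\Phi$ and apply Theorem A. ∎
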